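\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dimH}{\dim_{\mathcal{H}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Analytic functions and Mahler's classification]{Analytic functions, Mahler's classification and non-divergence at rational points}
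\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nonconstant real analytic function preserves Mahler's classification of numbers only if it is algebraic over $\Q(x)$. For a transcendental analytic function $f$, we show that the sequences of Mahler exponents of $\xi$ and $f(\xi)$ can be prescribed independently, and we compute the Hausdorff dimension of the joint level sets of the two irrationality exponents. We also show that every non-rational analytic function maps some Liouville number to a number of irrationality exponent $2$, which is the optimal form of Marques's recent answer to a question of Mahler. The main tool is a non-divergence theorem for lattices indexed by fractions of bounded denominator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper goes back to Maillet's work \cite{Mai} on Liouville numbers and to Mahler's classification \cite{Mah32} of transcendental numbers. For a transcendental $\xi\in\R$ and $n\ge1$, let $w_n(\xi)\in[n,\infty]$ be the supremum of those $w$ for which
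$$|P(\xi)|\le H(P)^{-w}$$
has infinitely many solutions $P\in\Z[X]$ of degree at most $n$. Here the height $H(P)$ is the largest absolute value of a coefficient. The irrationality exponent of $\xi$ is $\mu(\xi)=w_1(\xi)+1$, and $\xi$ is a Liouville number if $\mu(\xi)=\infty$. One calls $\xi$ an $S$-number if $w_n(\xi)/n$ is bounded, a $U$-number if some $w_n(\xi)$ is infinite, and a $T$-number otherwise. The algebraic numbers form a fourth class. Mahler proved that algebraically dependent transcendental numbers lie in the same class. Given a real analytic function $f$, this leads to two questions.
\begin{enumerate}
\item If $\xi$ and $f(\xi)$ always lie in the same class, must $f$ be algebraic? We call this the \emph{preservation problem}.
\item If $f$ is not algebraic, how are the exponents of $f(\xi)$ constrained by those of $\xi$, and how large is the set where both are prescribed? We call this the \emph{joint spectrum problem}.
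\end{enumerate}

The analogue of (1) for Liouville numbers is a well known question of Mahler \cite{Mah84}, see also \cite[Problem 44]{Bug}. Maillet had shown that nonconstant elements of $\Q(x)$ preserve the set of Liouville numbers, and Mahler asked which analytic functions do so. Transcendental entire functions can map certain uncountable sets of Liouville numbers to Liouville numbers \cite{MM15,MS}, and they can preserve both the set of algebraic numbers and its complement \cite{MM17}. Mahler's question was recently answered by Marques \cite{MarI}. He proved that for every non-rational analytic $f$ there are Liouville numbers $\xi$ with $\mu(f(\xi))$ at most an absolute constant, which is $100$ in one version of his preprint and $10$ in another. He treats rational functions with real coefficients in \cite{MarII}. These results do not decide (1), since a number with finite irrationality exponent can still be a $U$-number. For instance, $\sqrt x$ is not rational, and yet it preserves all four classes. As for (2), it is known how to make the exponents of $\xi$ and $f(\xi)$ large simultaneously: by Baire category \cite{AS}, or by Falconer's large intersection property \cite{Fal}. The difficulty is to make one of them large while keeping the other under exact control.

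In this paper we solve the preservation problem, and we show that for transcendental $f$ there is no constraint whatsoever in (2). In the four theorems below, $f$ is a nonconstant real valued analytic function on an open interval $U$. We call $f$ \emph{transcendental} if it is not algebraic over $\R(x)$.

The first two results are special cases of Theorem \ref{main}.

\begin{thm}\label{introA}
Let $f$ be transcendental, and let $\alpha,\beta$ be any transcendental real numbers. Then there are uncountably many $\xi\in U$ such that $\xi$ and $f(\xi)$ are transcendental and
$$w_n(\xi)=w_n(\alpha),\qquad w_n(f(\xi))=w_n(\beta)\qquad\text{for all }n\ge1.$$
\end{thm}

Since $T$-numbers exist \cite{Sch}, all nine pairs of classes $S,T,U$ occur for $(\xi,f(\xi))$, for example for $(\xi,e^\xi)$.

\begin{thm}\label{introB}
If $f\notin\R(x)$, then there are uncountably many Liouville numbers $\xi\in U$ with
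$$\mu(f(\xi))=2.$$
If $f$ is transcendental, one can moreover have $w_n(f(\xi))=n$ for all $n\ge 1$.
\end{thm}

By Dirichlet's theorem these values are the smallest possible. In \S\ref{sec:pres} we deduce the converse of Mahler's theorem.

\begin{thm}\label{introC}
The numbers $\xi$ and $f(\xi)$ lie in the same Mahler class for every transcendental $\xi\in U$ if and only if $f$ is algebraic over $\Q(x)$.
\end{thm}

The last result is a special case of Theorem \ref{dim}.

\begin{thm}\label{introD}
Let $f$ be transcendental and let $v,v'\in[2,\infty]$. Then
$$\dimH\{\xi\in U\mid \mu(\xi)=v,\ \mu(f(\xi))=v'\}=\frac{2}{\max\{v,v'\}},$$
and
$$\dimH\{\xi\in U\mid \mu(\xi)=v,\ w_n(f(\xi))=n\text{ for all }n\}=\frac2v.$$
\end{thm}

\subsection{Large intersections and exact exponents}
Sets of well approximable numbers have large intersections because the approximations they require can be arranged at widely separated scales, using a well distributed system of points at each scale \cite{BS,Fal}. Our construction follows this principle. To obtain exact exponents, however, we have to know that placing $\xi$ extremely close to a fraction $p/q$ does not make $f(\xi)$ well approximable by accident. So we must understand the numbers $f(p/q)$, $q\le Q$, at all heights up to $Q^C$, where $C$ is arbitrarily large. The strategy of combining such a count in two heights with a nested interval construction is that of Marques \cite{MarI}, whose count rests on the determinant method of Bombieri and Pila \cite{BP}. We also follow \cite{MarI} in localizing away from the zeros of Wronskians.

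\subsection{Non-divergence at rational points}
Theorem \ref{count} gives the required count with the optimal exponent, in every degree. It says that certain lattices attached to $p/q$ rarely have short vectors. For Lebesgue measure, statements of this kind are due to Kleinbock and Margulis \cite{KM}. But when $C$ is large the fractions are far too sparse for a measure estimate to say anything about them.

We argue in two stages. Suppose that many fractions in an interval of length slightly above $Q^{-2}$ give lattices with short vectors. We first show that this is explained by one algebraic family of sublattices, of some bounded degree $d$. This family produces short vectors at \emph{all} fractions of slightly smaller denominator in the interval, with a gain proportional to $d$. We then repeat the argument with the smaller denominators, and so on. When the denominators have size $Q^\tau$, a Wronskian estimate forces $d+1\gg1/\tau$. As $\int_0^1 d\tau/\tau$ diverges, the total gain eventually contradicts a trivial bound.

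\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects facts on lattices, fractions and Lebesgue measure. Section \ref{sec:nondiv} proves the counting theorem. Section \ref{sec:exp} contains the results on exponents and dimension, for countably many functions at once. We write $A\ll B$ or $A=O(B)$ if $|A|\le cB$, where $c$ depends only on data that have been fixed, and never on $Q$ or $H$.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
We use $|\cdot|$ for Lebesgue measure and for the Euclidean norm on $\R^N$ and its exterior powers. For $g\in\GL_N(\R)$, $\|g\|$ is the operator norm and $\lambda_1(g)$ is the length of a shortest nonzero vector of $g\Z^N$. A subgroup $\Lambda\subset\Z^N$ is primitive if $\Z^N/\Lambda$ is torsion free. If its rank is $k$, we let $\omega_\Lambda$ be a generator of $\bigwedge^k\Lambda$. This is a primitive vector of $\bigwedge^k\Z^N$, and $|g\omega_\Lambda|$ is the covolume of $g\Lambda$, equal to $1$ if $\Lambda=0$. Every nonzero decomposable element of $\bigwedge^k\Z^N$ is an integer multiple of some $\omega_\Lambda$.

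\subsection{Mahler's exponents and lattices}
For $H\ge1$ put
$$\cA_n(w,H)=\{y\in\R\mid |P(y)|\le H^{-w}\text{ for some nonzero }P\in\Z[X],\ \deg P\le n,\ H(P)\le H\}.$$
For transcendental $y$, the exponent $w_n(y)$ is the supremum of those $w$ for which $y\in\cA_n(w,H)$ for arbitrarily large $H$. By Sprind\v{z}uk's theorem \cite{Spr}, almost every $y$ has $w_n(y)=n$ for all $n$. See \cite[Chapters 3 and 4]{Bug}.

Let $w>n$ and $N=n+1$. Define $h(y)=h_{w,H}(y)\in\GL_N(\R)$ by
$$h(y)(a_0,\dots,a_n)=\Big(H^w\sum_{i=0}^n a_iy^i,\ \frac{a_1}{H},\dots,\frac{a_n}{H}\Big).$$
For $y$ in a fixed bounded set we have $\|h(y)\|\ll H^w$ and $\|h(y)^{-1}\|\ll H$. If $y\in\cA_n(w,H)$, then $\lambda_1(h(y))\le\sqrt N$. Conversely, with $\lambda=\lambda_1(h(y))$, there is a nonzero $P\in\Z[X]$ such that
\begin{equation}\label{dani}
\deg P\le n,\qquad H(P)\ll\lambda H,\qquad |P(y)|\le\lambda H^{-w}.
\end{equation}
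In particular $\lambda_1(h(y))\gg1$ if $y\notin\cA_n(w,H)$.

Let $e_0,\dots,e_n$ be the standard basis, let $k\geq1$, and let $\omega=\sum_S\omega_Se_S\in\bigwedge^k\R^N$. For $S'\subset\{1,\dots,n\}$ with $k-1$ elements, the coefficient of $e_0\wedge e_{S'}$ in $h(y)\omega$ gives
\begin{equation}\label{coord}
|h(y)\omega|\ge H^{w-n}\Big|\sum_{i\in\{0,\dots,n\}\setminus S'}\pm\,\omega_{S'\cup\{i\}}\,y^i\Big|,
\end{equation}
with signs depending only on $S'$ and $i$. Each coordinate of $\omega$ appears on the right for some $S'$.

\subsection{Farey fractions}
Fractions are written in lowest terms with positive denominator. Let $\cF_T$ be the set of fractions with denominator at most $T$. Its points are $T^{-2}$-separated, so for every interval $J$
\begin{equation}\label{sep}
\#(J\cap\cF_T)\le|J|T^2+1.
\end{equation}

\begin{lem}\label{farey}
Let $G$ be a measurable subset of a bounded interval $J$ with $|G|\ge\theta|J|>0$. If $T$ is large in terms of $\theta$ and $|J|$, then at least $\theta^2|J|T^2/32$ fractions with denominator in $[\theta T/8,T]$ lie within $8/(\theta T^2)$ of $G$.
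\end{lem}

\begin{proof}
By Dirichlet's theorem, every $x$ satisfies $|x-p/q|\le1/(qT)$ for some $p/q\in\cF_T$. The points of $J$ for which this holds with $q<\theta T/8$ have measure at most
$$\sum_{q<\theta T/8}(q|J|+3)\frac{2}{qT}\le\frac{\theta|J|}{4}+\frac{6(1+\log T)}{T}\le\frac{\theta|J|}2.$$
The rest of $G$ is covered by intervals of length $16/(\theta T^2)$ centred at fractions of the required kind.
\end{proof}

\subsection{Non-divergence for Lebesgue measure}
We need the following case of \cite[Proposition 3.2 and Theorem 5.2]{KM}.

\begin{thm}[Kleinbock--Margulis]\label{KM}
For each $N$ there are $C_0,\beta_0>0$ with the following property. Let $g:\R\to\GL_N(\R)$ have polynomial entries of degree less than $N$, let $J$ be a bounded interval, and let $0<\rho\le1/N$. If $\sup_{y\in J}|g(y)\omega_\Lambda|\ge\rho$ for every primitive $\Lambda\neq0$, then for all $\delta>0$
$$|\{y\in J\mid\lambda_1(g(y))<\delta\}|\le C_0(\delta/\rho)^{\beta_0}|J|.$$
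\end{thm}

It lets us pass from one good point to most points of an interval around it.

\begin{lem}\label{restart}
Fix $w'>w>n$ and a bounded interval $I$. There is $\beta>0$ such that the following holds. Let $1\le H_0\le H_1$, and let $J\subset I$ be an interval with $|J|^n\ge H_1^{n-w}$. Suppose that some $y_0\in J$ lies outside $\cA_n(w,H)$ for all $H\in[H_0,H_1]$. Then
$$\Big|J\cap\bigcup_{H\ge H_0}\cA_n(w',H)\Big|\ll H_0^{-\beta}|J|.$$
\end{lem}

\begin{proof}
We claim that $\sup_{y\in J}|h_{w,H}(y)\omega_\Lambda|\gg1$ for all $H\ge H_0$ and all primitive $\Lambda\ne0$. If $H\le H_1$, then $\lambda_1(h_{w,H}(y_0))\gg1$, and the claim follows from Minkowski's theorem. If $H>H_1$, it follows from \eqref{coord}, because a nonzero integer polynomial of degree at most $n$ has supremum norm $\gg|J|^n$ on $J$.

Fix $1<\sigma<w'/w$. Suppose that $y\in I\cap\cA_n(w',H')$ with $H'\ge H_0$, and let $H$ be the power of $2$ in $[H'^\sigma,2H'^\sigma)$. Then
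$$\lambda_1(h_{w,H}(y))\ll H'^{\,\sigma w-w'}+H'^{\,1-\sigma}\ll H^{-\beta'}$$
for a fixed $\beta'>0$. Apply Theorem \ref{KM} and sum over the powers of two $H\ge H_0$.
\end{proof}

\subsection{Wronskians}
Recall that the Wronskian of linearly independent analytic functions on an interval does not vanish identically.

\begin{lem}\label{wronski}
Fix functions $\varphi_1,\dots,\varphi_m$, analytic near a compact interval $I$, whose Wronskian has no zero in $I$. Then $\sup_J|F|\ge|J|^m$ for all sufficiently short intervals $J\subset I$ and all nontrivial integer linear combinations $F$ of the $\varphi_i$.
\end{lem}

\begin{proof}
Let $A\ge1$ be the norm of the coefficient vector of $F$, and let $x_0\in J$. The hypothesis gives $\max_{l<m}|F^{(l)}(x_0)|\gg A$. Hence the Taylor polynomial of $F$ at $x_0$ of degree $m-1$ has supremum norm $\gg A|J|^{m-1}$ on $J$. The remainder is $O(A|J|^m)$.
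\end{proof}

\subsection{Hausdorff dimension}
The Jarn\'ik--Besicovitch theorem states that $\dimH\{y\mid\mu(y)\ge v\}=2/v$ for $v\in[2,\infty]$, see \cite[Chapter 5]{Bug}. For lower bounds we use \cite[Example 4.6]{FalBook}.

\begin{lem}\label{cantor}
Let $\cJ_1,\cJ_2,\dots$ be finite families of disjoint compact intervals, with decreasing unions and with lengths tending to zero. Suppose that each interval of $\cJ_k$ contains at least $\nu_k\ge2$ intervals of $\cJ_{k+1}$, separated by gaps of length at least $\epsilon_k$, where $\epsilon_k>0$ is strictly decreasing. Then
$$\dimH\bigcap_k\bigcup_{J\in\cJ_k}J\ \ge\ \liminf_{k\to\infty}\frac{\log(\nu_1\cdots\nu_k)}{-\log(\nu_{k+1}\epsilon_{k+1})}.$$
\end{lem}

\section{Non-divergence at rational points}\label{sec:nondiv}

Fix integers $N,L\ge2$ and a compact interval $I$. Let $Q$ be a large real parameter, and set
$$K=Q^{1/L},\qquad M=NL^3+2NL,\qquad\eta=\frac1{6M^2}.$$

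\subsection{A potential on lattices}
For $g\in\GL_N(\R)$ define
$$\Phi(g)=\min_\Lambda K^{-(\rk\Lambda)^2}|g\omega_\Lambda|,$$
where $\Lambda$ runs over all primitive subgroups of $\Z^N$, including $0$. A minimizer is a vertex of the canonical polygon of the lattice in the sense of \cite{Gra}. Weights with exponents quadratic in the rank are familiar from \cite{EMM}. From the definition and Minkowski's theorem,
\begin{equation}\label{phi}
K^{-N^2}\min\{1,\|g^{-1}\|^{-N}\}\le\Phi(g)\le\frac{\lambda_1(g)}{K},\qquad\text{and}\qquad \Phi(g)<1\ \Longrightarrow\ \lambda_1(g)\ll K^N.
\end{equation}
The purpose of the weights is to create a gap between a minimizer and the rest of the lattice. Let $\Lambda^\perp$ be the group of integer row vectors annihilating $\Lambda$.

\begin{lem}\label{gap}
Suppose that $\Phi(g)$ is attained at a subgroup $\Lambda$ of rank $k$, where $0<k<N$. Then $\Lambda$ contains $k$ independent vectors $v$ with $|gv|\ll K^{2k-1}$, and $\Lambda^\perp$ contains $N-k$ independent vectors $u$ with $|ug^{-1}|\ll K^{-2k-1}$.
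\end{lem}

\begin{proof}
Let $\Delta$ be a lattice of rank $m\geq1$ with last successive minimum $\lambda$. Let $\Delta'$ be its intersection with the span of independent vectors realizing the first $m-1$ minima. Minkowski's second theorem gives $\lambda\ll\operatorname{covol}\Delta/\operatorname{covol}\Delta'$.

For $\Delta=g\Lambda$ this ratio is at most $K^{k^2-(k-1)^2}$, by minimality. For $\Delta=\Lambda^\perp g^{-1}$ we have $\Delta'=\Lambda_1^\perp g^{-1}$, with $\Lambda_1$ primitive of rank $k+1$. The covolumes of $\Delta$ and $\Delta'$ are $|g\omega_\Lambda|/|\det g|$ and $|g\omega_{\Lambda_1}|/|\det g|$. By minimality their ratio is at most $K^{k^2-(k+1)^2}$.
\end{proof}

\subsection{Algebraicity on short intervals}

\begin{defn}[Tame map]
A map $g$ with values in $\GL_N(\R)$ is \emph{tame} on an interval $J$ if there is a matrix $\tilde g$ of real polynomials of degree at most $L$ such that, for all $x\in J$ and $v\in\R^N$,
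$$\|g(x)^{\pm1}\|\le Q^L,\qquad\tfrac12|g(x)v|\le|\tilde g(x)v|\le2|g(x)v|.$$
\end{defn}

The singular values of $\tilde g(x)g(x)^{-1}$ then lie in $[1/2,2]$. So replacing $g$ by $\tilde g$ changes the norms of row vectors and of $k$-vectors only by bounded factors.

\begin{defn}[Algebraic family]
An \emph{algebraic family} of rank $k\ge1$ and degree $d\geq0$ is a homogeneous polynomial $W(X,Y)$ of degree $d$ with coefficients in $\bigwedge^k\Z^N$, whose coordinates have no common factor in $\Z[X,Y]$ other than $\pm1$, and whose real values are all decomposable.
\end{defn}

The coordinates of such a $W$ have no common zero in $\C^2\setminus\{0\}$. Thus for each fraction $p/q$, the vector $W(p,q)$ is a nonzero integer multiple of some $\omega_\Lambda$, and
\begin{equation}\label{special}
\Phi(g)\le K^{-k^2}q^d\,|gW(p/q,1)|\qquad\text{for all }g\in\GL_N(\R).
\end{equation}

\begin{prop}\label{local}
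Let $\theta,\varepsilon>0$, and let $Q$ be large in terms of $N,L,I,\theta,\varepsilon$. Let $1\le T\le Q$ and $0<\delta<1$. Let $g$ be tame on an interval $J\subset I$ with
$$Q^{5\eta}\le|J|T^2\le2Q^{5\eta}.$$
Suppose that $\Phi(g(r))\le\delta$ for at least $\theta|J|T^2$ points $r\in J\cap\cF_T$. Then there is an algebraic family $W$, of some rank $k$ and of degree $d\le NM$, such that
\begin{equation}\label{localbound}
|g(x)W(x,1)|\le Q^\varepsilon K^{k^2}\delta\,\Big(\frac{Q^\eta}{T}\Big)^d\qquad\text{for all }x\in J.
\end{equation}
\end{prop}

\begin{proof}
All implied constants and $o(1)$ terms depend only on $N,L,I,\theta$. For each of the given points $r$, choose a subgroup $\Lambda_r$ attaining $\Phi(g(r))$. It is nonzero, as $\delta<1$. By \eqref{sep}, only $O(Q^{3\eta})$ of the points have denominator less than $TQ^{-\eta}$. Hence there is a set $\cX$ of $\gg Q^{5\eta}$ of them, with denominators at least $TQ^{-\eta}$, for which all $\Lambda_r$ have the same rank $k$. If $k=N$, take $W=\omega_{\Z^N}$ and $d=0$, and go to Step 3. Otherwise remove a set $\cY$ of $M$ points from $\cX$.

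\smallskip
\textbf{Step 1: a matrix of bounded rank.}
For $r=p/q\in\cX$ and $s=a/b\in\cY$, let $v_{r,1},\dots,v_{r,k}\in\Lambda_r$ and $u_{s,1},\dots,u_{s,N-k}\in\Lambda_s^\perp$ be given by Lemma \ref{gap}. Consider the rational matrix
$$\mathcal{L}=\left(\frac{u_{s,i}\,v_{r,j}}{aq-bp}\right),$$
with rows indexed by $(s,i)$ and columns by $(r,j)$. This is a Loewner matrix. The connection between the rank of such matrices and rational interpolation is classical \cite{Low,AA}, and we prove what we need of it in Step 2.

We claim that $\rk\mathcal{L}<M$. Write $\tilde g(s)-\tilde g(r)=(s-r)\sum_{l=0}^{L-1}s^lG_l(r)$, with polynomial matrices $G_l$. For $u=u_{s,i}$ and $v=v_{r,j}$ we have $uv=u\tilde g(s)^{-1}\tilde g(s)v$. As $aq-bp=bq(s-r)$, this gives
$$\frac{uv}{aq-bp}=\frac{\big(u\tilde g(s)^{-1}\big)\big(\tilde g(r)v\big)}{aq-bp}+\sum_{l=0}^{L-1}\frac{s^l\,u\tilde g(s)^{-1}}{b}\cdot\frac{G_l(r)v}{q}.$$
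Write accordingly $\mathcal{L}=\mathcal{L}_1+\mathcal{L}_2$. By Lemma \ref{gap}, the entries of $\mathcal{L}_1$ are $O(K^{-2})$. The rank of $\mathcal{L}_2$ is at most $NL$. Tameness gives $|u||v|\ll Q^{2L}$, so the entries of $\mathcal{L}$, and hence those of $\mathcal{L}_2$, are $O(Q^{2L})$.

Expand an $M\times M$ minor of $\mathcal{L}$ by linearity in its rows. Terms with more than $NL$ rows from $\mathcal{L}_2$ vanish. So the minor is
$$\ll Q^{2NL^2}K^{-2(M-NL)}=Q^{-2N}.$$
On the other hand $|aq-bp|\le|J|T^2\le2Q^{5\eta}$, so the minor is a rational number with denominator $\ll Q^{5\eta M^2}=Q^{5/6}$. It is therefore zero, which proves the claim.

\smallskip
\textbf{Step 2: the family.}
Let $\mathcal{N}$ be the space of rational row vectors $z=(z_{s,i})$ with $z\mathcal{L}=0$. It is defined by fewer than $M$ linear equations in $O(1)$ unknowns, with integer coefficients of size $Q^{O(1)}$. By Cramer's rule it has a basis of integer vectors of size $Q^{O(1)}$.

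For some $s_0\in\cY$, the projection $z\mapsto(z_{s_0,i})_i$ maps $\mathcal{N}$ onto $\Q^{N-k}$. Indeed, otherwise $M$ nonzero linear forms in disjoint sets of variables would vanish on $\mathcal{N}$. Choose $N-k$ basis vectors with independent projections. To each chosen $z$ attach the row vector of binary forms
$$A_z(X,Y)=\sum_{s\in\cY}\Big(\sum_iz_{s,i}u_{s,i}\Big)\prod_{a'/b'\in\cY\setminus\{s\}}(a'Y-b'X).$$
The equation $z\mathcal{L}=0$ says that $A_z(p,q)$ annihilates $\Lambda_r$ for every $r=p/q\in\cX$. If $s_0=a_0/b_0$, only the term $s=s_0$ survives in $A_z(a_0,b_0)$, so these $N-k$ row vectors are independent.

Let $W_0(X,Y)$ be the Hodge dual of the exterior product of the $A_z$. It is a nonzero form of degree at most $NM$, with coefficients in $\bigwedge^k\Z^N$ of size $Q^{O(1)}$. Each nonzero real value of $W_0$ is a decomposable vector representing the common kernel of the $A_z$. Divide $W_0$ by the greatest common divisor of its coordinates in $\Z[X,Y]$. Decomposability is a closed condition, so the quotient $W$ is an algebraic family, of some degree $d\le NM$. Its coefficients have size $Q^{O(1)}$, by Gelfond's inequality $H(F)H(G)\ll H(FG)$ for polynomials of bounded degree. Discard from $\cX$ the at most $NM$ points with $W_0(p,q)=0$.

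\smallskip
\textbf{Step 3: common divisors.}
For every $r=p/q\in\cX$ we now have
$$W(p,q)=\pm m_r\,\omega_{\Lambda_r}$$
with a positive integer $m_r$. We claim that there are $\cX'\subset\cX$ and an integer $m$ such that
\begin{equation}\label{gcd}
\#\cX'\ge Q^{-o(1)}|J|T^2,\qquad m_r=m\le Q^{o(1)}\quad\text{for all }r\in\cX'.
\end{equation}
If $d=0$, then all $m_r=1$. Let $d\geq1$, and let $F$ be a nonzero coordinate of $W$. Some linear combination $G$ of the coordinates, with bounded integer coefficients, vanishes at none of the at most $d$ projective zeros of $F$. The resultant $R$ of $F$ and $G$ is a nonzero integer of size $Q^{O(1)}$. Both $RX^{2d-1}$ and $RY^{2d-1}$ lie in the ideal $(F,G)$ of $\Z[X,Y]$, so every $m_r$ divides $R$. As $R$ has $Q^{o(1)}$ divisors, $m_r$ takes a constant value $m$ on a set $\cX'$ of the required size.

Some $d+1$ consecutive points $p_0/q_0,\dots,p_d/q_d$ of $\cX'$ lie in an interval of length $O(|J|/\#\cX')\le Q^{o(1)}T^{-2}$. Hence the positive integer $D=\prod_{i<j}|q_jp_i-p_jq_i|$ is at most $Q^{o(1)}$. By Lagrange's formula,
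$$W(X,Y)=\sum_{i=0}^dW(p_i,q_i)\prod_{j\ne i}\frac{q_jX-p_jY}{q_jp_i-p_jq_i}.$$
So $m$ divides all coefficients of $DW$. Those of $W$ are coprime, whence $m\mid D$. This proves \eqref{gcd}.

\smallskip
\textbf{Step 4: interpolation.}
The vector $V(x)=\tilde g(x)W(x,1)$ is a polynomial in $x$ of degree at most $NL+d$. For $r=p/q\in\cX'$,
$$|V(r)|\ll mq^{-d}|g(r)\omega_{\Lambda_r}|\le Q^{o(1)}K^{k^2}\delta\,(Q^\eta/T)^d.$$
The set $\cX'$ is $T^{-2}$-separated. By \eqref{gcd} it therefore contains $NL+d+1$ points at mutual distances at least $Q^{-o(1)}|J|$. Lagrange interpolation at these points extends the bound on $V$ to all of $J$, at the cost of another factor $Q^{o(1)}$. This gives \eqref{localbound}.
\end{proof}

\subsection{Descent to smaller denominators}
Fix $\tau$ with $1/L\le\tau<1/2$, so that $5\eta<\tau$. Put $\tau_j=1-2\eta j$, and let $j_0$ be the least index with $\tau_{j_0}<\tau$. Note that $\tau_{j_0}>0$.

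\begin{prop}\label{descent}
Let $\theta>0$, and let $Q$ be large in terms of $N,L,I,\tau,\theta$. Let $g:I\to\GL_N(\R)$ be tame on every subinterval of length at most $Q^{-\tau}$. Suppose that $\lambda_1(g(r))\le\sqrt N$ for at least $\theta Q^2$ points $r\in I\cap\cF_Q$. Then there are integers $0\le d_j\le NM$, for $0\le j<j_0$, with the following properties.
\begin{enumerate}
\item For each $j<j_0$ there are an interval $J\subset I$ with $Q^{-2\tau_j}\le|J|\le Q^{-\tau}$ and an algebraic family $W$ of degree $d_j$ such that $|g(x)W(x,1)|\le K^{N^2}$ on $J$.
\item Some $r\in I\cap\cF_{Q^\tau}$ satisfies $\Phi(g(r))<Q^{-\eta(d_0+\dots+d_{j_0-1})}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $T_j=Q^{\tau_j}$ and $\varepsilon=1/(2Lj_0)$, so that $\sqrt NK^{-1}Q^{j_0\varepsilon}<1$. We choose the $d_j$ inductively so that
\begin{equation}\label{ind}
\Phi(g(r))\le\delta_j:=\sqrt NK^{-1}Q^{j\varepsilon-\eta(d_0+\dots+d_{j-1})}
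\end{equation}
holds for at least $\theta_jT_j^2$ points $r\in I\cap\cF_{T_j}$, where $\theta_j>0$ is independent of $Q$ and $g$. For $j=0$ this follows from \eqref{phi}. For $j=j_0$ it gives (2).

Assume it for some $j<j_0$. Divide $I$ into equal intervals $J$ with $Q^{5\eta}\le|J|T_j^2\le2Q^{5\eta}$. Then $Q^{-2\tau_j}\le|J|\le Q^{-\tau}$. Call $J$ \emph{rich} if it contains at least $\theta_j|J|T_j^2/(2|I|)$ of the points in \eqref{ind}. The rich intervals together contain at least $\theta_jT_j^2/2$ such points. By \eqref{sep}, their total length is at least $\theta_j/4$.

Proposition \ref{local}, with $T=T_j$ and $\delta=\delta_j$, gives an algebraic family on each rich interval. Let $d_j$ be a degree which occurs most often, and keep only the rich intervals with this degree. Their total length is $\gg1$. Any one of them satisfies (1), because $Q^\varepsilon\delta_j<1$ and $Q^\eta\le T_j$.

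If $r\in\cF_{T_{j+1}}$ lies in an interval that was kept, then \eqref{special} and \eqref{localbound} give
$$\Phi(g(r))\le Q^\varepsilon\delta_j\Big(\frac{Q^\eta T_{j+1}}{T_j}\Big)^{d_j}=\delta_{j+1}.$$
To count these $r$, apply Lemma \ref{farey} to the union $G\subset I$ of the middle halves of the kept intervals. It gives $\gg T_{j+1}^2$ points of $\cF_{T_{j+1}}$ within $O(T_{j+1}^{-2})$ of $G$. Since $|J|T_{j+1}^2\ge Q^\eta$, they all lie in kept intervals. This completes the induction.
\end{proof}

\subsection{The counting theorem}

\begin{thm}\label{count}
Let $f$ be real analytic near a compact interval $I$, let $n\ge1$, and let $0<c<C$. Assume one of the following.
\begin{enumerate}
\item[(a)] The functions $1,f,\dots,f^n$ are linearly independent over $\R(x)$, and $w>n$.
\item[(b)] We have $f(x)=x+\alpha$ with $\alpha$ transcendental, and $w>w_n(\alpha)$.
\end{enumerate}
Then, as $Q\to\infty$,
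$$\#\{r\in I\cap\cF_Q\mid f(r)\in\cA_n(w,H)\text{ for some }H\in[Q^c,Q^C]\}=o(Q^2).$$
\end{thm}

\begin{proof}
Suppose not. For $\sigma>1$ and $H^{1/\sigma}\le H'\le H$ we have $\cA_n(w,H')\subset\cA_n(w/\sigma,H)$. The range $[Q^c,Q^C]$ is covered by finitely many ranges $[Q^{t/\sigma},Q^t]$, with the exponents $t$ independent of $Q$. So, after decreasing $w$ slightly, we may assume the following: there are $t,\theta>0$ and a sequence of $Q\to\infty$ such that, with $H=Q^t$,
\begin{equation}\label{many}
f(r)\in\cA_n(w,H)\quad\text{for at least $\theta Q^2$ points }r\in I\cap\cF_Q.
\end{equation}

Put $N=n+1$ and $g(x)=h_{w,H}(f(x))$. We will choose $\tau\in(0,1/2)$ small and then $L$ large, with $\tau L>1+t(w+1)$. On an interval of length at most $Q^{-\tau}$, the Taylor polynomial $\tilde g$ of $g$ of degree $L$ satisfies
$$\|(\tilde g(x)-g(x))g(x)^{-1}\|\ll H^{w+1}Q^{-\tau L}\le Q^{-1}.$$
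Also $\|g(x)^{\pm1}\|\ll H^w\le Q^{L-1}$. Thus $g$ is tame on such intervals, and Proposition \ref{descent} applies.

\smallskip
\textbf{Case (a).}
Put $\gamma=t(w-n)/2$. Choose $\tau$ and $L$ so that, in addition,
$$\frac{\gamma}{4N}\log\frac1{2\tau}>tN+3,\qquad\frac{N^2}{L}\le\min\{\gamma,1\}.$$
For each $d\le NM$, the $N(d+1)$ functions $x^lf(x)^i$, with $0\le l\le d$ and $0\le i\le n$, are linearly independent over $\R$. So the Wronskians of these systems have finitely many zeros in $I$. By \eqref{sep}, sufficiently small fixed neighbourhoods of these zeros contain at most $\theta Q^2/2$ points of $\cF_Q$. Passing to a subinterval and a subsequence, and decreasing $\theta$, we may assume that \eqref{many} holds and that the Wronskians have no zero in $I$.

Let $j<j_0$, and let $J$ and $W$ be as in Proposition \ref{descent}(1). Apply \eqref{coord} with $y=f(x)$ and $\omega=W(x,1)$, choosing $S'$ so that a nonzero coordinate of $W$ appears. We get a nontrivial integer combination $F$ of the functions $x^lf(x)^i$, $l\le d_j$, $i\le n$, such that
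$$\sup_J|F|\le H^{n-w}K^{N^2}\le Q^{-\gamma}.$$
By Lemma \ref{wronski}, the left side is at least $Q^{-2\tau_jN(d_j+1)}$. Hence $d_j+1\ge\gamma/(2N\tau_j)$. Since $\eta j_0<1$ and $\tau_{j_0-1}<2\tau$,
$$\eta\sum_{j<j_0}d_j\ \ge\ \frac{\gamma}{4N}\sum_{j<j_0}\frac{2\eta}{\tau_j}-1\ \ge\ \frac\gamma{4N}\int_{2\tau}^1\frac{ds}{s}-1\ >\ tN+2.$$
Proposition \ref{descent}(2) now gives a point with $\Phi(g(r))<Q^{-tN-2}$. But \eqref{phi} gives $\Phi(g(r))\gg K^{-N^2}H^{-N}\ge Q^{-tN-1}$, a contradiction.

\smallskip
\textbf{Case (b).}
By Proposition \ref{descent}(2) and \eqref{phi}, there is $r=p/q\in I$ with $q\le Q^\tau$ and $\lambda_1(g(r))\ll K^N$. Let $P$ be given by \eqref{dani} at $y=\alpha+r$. Then $P^*(X)=q^nP(X+r)$ is a nonzero integer polynomial with
$$H(P^*)\ll H^{1+\beta},\qquad|P^*(\alpha)|\ll H^{\beta-w},\qquad\text{where }\beta=\frac{n\tau+N/L}{t}.$$
As $H$ is arbitrarily large, $w_n(\alpha)\ge(w-\beta)/(1+\beta)$. This is false if $\tau$ is small and $L$ is large.
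\end{proof}

\section{Exponents of values of analytic functions}\label{sec:exp}

Let $I$ be a compact interval. Let $f_1,f_2,\dots$ be a finite or infinite sequence of real functions, each analytic near $I$ and with no critical point in $I$. Let $\alpha_1,\alpha_2,\dots$ be transcendental real numbers, and write $w_{i,n}=w_n(\alpha_i)$. Given a set $\cS$ of pairs $(i,n)$, we study
$$E=\{\xi\in I\mid f_i(\xi)\text{ is transcendental and }w_n(f_i(\xi))=w_{i,n}\text{ for all }(i,n)\in\cS\}.$$

\begin{defn}\label{adm}
A pair $(j,m)\in\cS$ is \emph{exceptional} if $w_{j,m}>m$. The data above are \emph{admissible} if the following holds. Whenever $(j,m)$ is exceptional and $(i,n)\in\cS$ satisfies $i\ne j$ and $w_{i,n}<\infty$, the functions $1,f_i,\dots,f_i^n$ are linearly independent over $\R(f_j)$.
\end{defn}

If the $f_i$ are pairwise algebraically independent over $\R$, then every choice of $\cS$ and of the $\alpha_i$ is admissible.

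\subsection{Prescribing the exponents}

\begin{thm}\label{main}
For admissible data, $E$ is uncountable.
\end{thm}

\begin{proof}
If no pair is exceptional, $E$ has full measure by Sprind\v{z}uk's theorem. Otherwise take a sequence $(j_k,m_k)_{k\ge1}$ of exceptional pairs in which each one appears infinitely often. Let $\cS_k$ be the finite set of $(i,n)\in\cS$ with $i,n<k$ and $w_{i,n}<\infty$. Call $x\in I$ \emph{$(k,\varepsilon)$-good at height $H$} if
$$f_i(x)\notin\cA_n(w_{i,n}+\varepsilon,H)\qquad\text{for all }(i,n)\in\cS_k.$$
We construct finite families $\cJ_k$ of disjoint compact intervals, and increasing numbers $H_k\ge2^k$, such that each $J\in\cJ_k$ has the following property:
\begin{itemize}
\item[$(P_k)$] the set $G_J$ of points of $J$ which are $(k,2/k)$-good at all heights $H\ge H_k$ has measure at least $|J|/2$.
\end{itemize}
As $\cS_1$ is empty, we can start with $\cJ_1=\{I\}$ and $H_1=2$. Suppose that $\cJ_k$ and $H_k$ are given, and write $(j,m)=(j_k,m_k)$.

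\smallskip
\textbf{Step 1: the new intervals.}
Put
$$\phi=f_j-\alpha_j,\qquad B=mk(k+2),\qquad z_k=\min\{w_{j,m}-1/k,\ k\}.$$
There are arbitrarily large $R$ with $\alpha_j\in\cA_m(z_k,R)$. Take such an $R$, large enough for all that follows, and put $Q=Q_k=R^{1/(mk)}$. Put $H_{k+1}=Q^c$, where $c\in(0,1)$ is fixed beforehand so that $c(w_{i,n}+3)<1$ for all $(i,n)\in\cS_k$.

Let $J\in\cJ_k$. Lemma \ref{farey}, applied to $\phi(G_J)\subset\phi(J)$, gives $\gg|J|Q^2$ fractions $r=p/q$ with $Q\ll q\le Q$ that lie within $O(Q^{-2})$ of $\phi(G_J)$. Since $B>2$, all but $O(1)$ of them satisfy $[r,r+Q^{-B}]\subset\phi(J)$. For these $r$ put
$$J_r=\phi^{-1}\big([r,r+Q^{-B}]\big)\subset J.$$
The intervals $J_r$ have length $\gg Q^{-B}$ and are separated by gaps of length $\gg Q^{-2}$. All implied constants in this step depend only on $f_j$ and $I$.

\smallskip
\textbf{Step 2: heights up to $H_{k+1}$.}
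We claim that every $x\in J_r$ is $(k,3/k)$-good at all heights $H\in[H_k,H_{k+1}]$. Choose $x'\in G_J$ with $|x-x'|\ll Q^{-2}$. Suppose that $(i,n)\in\cS_k$ and that a polynomial $P$ witnesses $f_i(x)\in\cA_n(w_{i,n}+3/k,H)$. As $H^{1/k}\ge2$ and $H^{w_{i,n}+3}\le Q$,
$$|P(f_i(x'))|\le\tfrac12H^{-w_{i,n}-2/k}+O(HQ^{-2})\le H^{-w_{i,n}-2/k}.$$
This contradicts $x'\in G_J$.

\smallskip
\textbf{Step 3: heights beyond $H_{k+1}$.}
Let $(i,n)\in\cS_{k+1}$, and put
$$f=f_i\circ\phi^{-1},\qquad w=w_{i,n}+\frac1{k+1},\qquad w'=w_{i,n}+\frac2{k+1},\qquad C=(B+1)(k+1)^2.$$
If $i\ne j$, admissibility gives hypothesis (a) of Theorem \ref{count} on $\phi(I)$. If $i=j$, then $f(x)=x+\alpha_j$ and hypothesis (b) holds. In either case, for all but $o(Q^2)$ of our fractions $r$, the point $f(r)\in f_i(J_r)$ lies outside $\cA_n(w,H)$ for all $H\in[Q^c,Q^C]$.

We have $|f_i(J_r)|^n\gg Q^{-Bk}$ and $C(w-n)\ge(B+1)(k+1)$. So for these $r$, Lemma \ref{restart} applies to the interval $f_i(J_r)$ and the range $[Q^c,Q^C]$. It shows that $\bigcup_{H\ge H_{k+1}}\cA_n(w',H)$ occupies a proportion $o(1)$ of $f_i(J_r)$, uniformly in $r$.

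The set $\cS_{k+1}$ is finite and each $f_i$ is bi-Lipschitz. Hence all but $o(Q^2)$ of the intervals $J_r$ satisfy $(P_{k+1})$. Let $\cJ_{k+1}$ consist of those which do, for all $J\in\cJ_k$. For large $Q$, each $J\in\cJ_k$ keeps at least half of its intervals $J_r$.

\smallskip
\textbf{Step 4: a good approximation.}
Let $P$ witness $\alpha_j\in\cA_m(z_k,R)$, and put $P_r(X)=q^mP(X-r)\in\Z[X]$. For $x\in J_r$ we have $|f_j(x)-r-\alpha_j|\le Q^{-B}=R^{-k-2}$. Therefore
$$H(P_r)\ll R^{1+1/k},\qquad|P_r(f_j(x))|\ll R^{1/k}\big(R^{-z_k}+R^{-k-1}\big)\ll R^{1/k-z_k}.$$
As $R$ is large, this gives
\begin{equation}\label{lower}
f_j(x)\in\cA_m\Big(\frac{z_k-2/k}{1+2/k},\ R^{1+2/k}\Big)\qquad\text{for all }x\in J_r.
\end{equation}

\smallskip
\textbf{Step 5: conclusion.}
The set $\mathcal{C}=\bigcap_k\bigcup_{J\in\cJ_k}J$ is a Cantor set. For all but countably many $\xi\in\mathcal{C}$, every $f_i(\xi)$ is transcendental. Fix such a $\xi$ and a pair $(i,n)\in\cS$.

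If $w_{i,n}$ is finite, then $(i,n)\in\cS_k$ for all large $k$. Applying Step 2 at the stages $k,k+1,\dots$, we see that $f_i(\xi)\notin\cA_n(w_{i,n}+3/k,H)$ for all $H\ge H_k$. Hence $w_n(f_i(\xi))\le w_{i,n}$. The reverse inequality is Dirichlet's theorem if $(i,n)$ is not exceptional. If it is exceptional, the reverse inequality follows from \eqref{lower}, on letting $k\to\infty$ through the indices with $(j_k,m_k)=(i,n)$. Thus $\xi\in E$.
\end{proof}

To obtain Theorems \ref{introA} and \ref{introB}, take $f_1(x)=x$ and $f_2=f$ on a compact interval $I\subset U$ where $f'\ne0$. For Theorem \ref{introA}, let $\alpha_1=\alpha$, $\alpha_2=\beta$, and let $\cS$ contain all pairs. For Theorem \ref{introB}, let $\alpha_1$ be a Liouville number and choose $\alpha_2$ with $w_n(\alpha_2)=n$ for all $n$. Take $\cS=\{(1,1),(2,1)\}$, and add all pairs $(2,n)$ if $f$ is transcendental. Only $(1,1)$ is exceptional, so these data are admissible.

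\subsection{Dimension of the level sets}
To compute dimensions we use longer intervals in Step 1. This requires an elementary substitute for case (b) of Theorem \ref{count}.

\begin{lem}\label{own}
Fix $B>2$, $w>B-1$, $c,\kappa>0$ and a bounded interval $I'$. For all but $o(Q^2)$ fractions $r=p/q\in I'$ with $\kappa Q\le q\le Q$, we have, uniformly in $r$,
$$\Big|[r,r+Q^{-B}]\cap\bigcup_{H\ge Q^c}\cA_1(w,H)\Big|=o(Q^{-B}).$$
\end{lem}

\begin{proof}
Each point $y$ of this intersection satisfies $|by-a|\le\max\{b,Q^c\}^{-w}$ for some fraction $a/b$. If $a/b=r$, then $|y-r|\le(\kappa Q)^{-w-1}=o(Q^{-B})$.

Next consider $b\ge Q^{B-1}/2$. By \eqref{sep}, the number of relevant fractions with $b$ in a dyadic range $[Z,2Z)$, $Z\ge Q^{B-1}/2$, is $\ll Q^{-B}Z^2+1\ll Q^{-B}Z^2$. Each accounts for measure $O(Z^{-w-1})$. As $w>1$, the sum over all these ranges is $o(Q^{-B})$.

In the remaining case $|r-a/b|\ge1/(bQ)\ge2|y-r|$, and so
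$$Q^{-1}\le|br-a|\le2\max\{b,Q^c\}^{-w}.$$
This forces $b\le(2Q)^{1/w}$, and there are $O(b)$ values of $a$ for each $b$. By \eqref{sep}, the number of $r$ for which this case occurs at all is
$$\ll\sum_{b\le(2Q)^{1/w}}\big(Q^2\max\{b,Q^c\}^{-w}+b\big)\ll Q^{2-c(w-1)}+Q^{2/w}=o(Q^2).$$
\end{proof}

\begin{thm}\label{dim}
Let the data be admissible. Suppose that whenever $(j,m)$ is exceptional, $(j,1)$ is the only pair in $\cS$ with first entry $j$. Let $v$ be the supremum of $\mu(\alpha_j)$ over the exceptional pairs, with $v=2$ if there are none. Then
$$\dimH E=\frac2v.$$
\end{thm}

\begin{proof}
\textbf{Upper bound.} This follows from the Jarn\'ik--Besicovitch theorem, since each $f_j$ is bi-Lipschitz.

\smallskip
\textbf{Lower bound.} We may assume that $2<v<\infty$. Repeat the construction in the proof of Theorem \ref{main} with
$$\phi=f_j,\qquad B=\mu(\alpha_j)\in(2,v],$$
and with $Q=Q_k$ any sufficiently large number. The construction of the $J_r$ and Step 2 are unchanged, and so is Step 3 for $i\ne j$. The only possible pair with $i=j$ is $(j,1)$. For it we use Lemma \ref{own}, with exponent $w_{j,1}+2/(k+1)>B-1$. Step 4 is replaced by the inequality $|f_j(x)-p/q|\le q^{-B}$ for $x\in J_r$. As before, all but countably many points of the Cantor set $\mathcal{C}$ lie in $E$.

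Let $\ell_k$ be the least length of an interval in $\cJ_k$. By Steps 1 and 3, there are constants $\kappa_k\in(0,1)$, depending only on $f_{j_k}$ and $I$, such that Lemma \ref{cantor} applies with
$$\nu_k=\lceil\kappa_k\ell_kQ_k^2\rceil,\qquad\epsilon_k=\kappa_kQ_k^{-2},\qquad\text{and moreover}\quad\ell_{k+1}\ge\kappa_kQ_k^{-v}.$$
Thus $\nu_{k+1}\epsilon_{k+1}\ge\kappa_k\kappa_{k+1}^2Q_k^{-v}$. The numbers $\ell_k,\kappa_k,\kappa_{k+1}$ are known before $Q_k$ is chosen, so we can make their logarithms $o(\log Q_k)$. Lemma \ref{cantor} then gives $\dimH\mathcal{C}\ge2/v$.
\end{proof}

Every element of $[2,\infty]$ is the irrationality exponent of a transcendental number, as one sees from continued fractions. So the lower bounds in Theorem \ref{introD} follow from the two choices of $\cS$ used for Theorem \ref{introB}. The upper bounds follow from the Jarn\'ik--Besicovitch theorem, since $f$ is locally bi-Lipschitz off a countable set.

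\subsection{The preservation problem}\label{sec:pres}

\begin{proof}[Proof of Theorem \ref{introC}]
Suppose that $f$ is algebraic over $\Q(x)$. Then $F(x,f(x))=0$ for some irreducible $F\in\Q[X,Y]$, and $F$ involves both variables because $f$ is nonconstant. So $F(X,y)$ is a nonzero polynomial for every algebraic $y$. Hence if $\xi$ is transcendental, so is $f(\xi)$. The two numbers are algebraically dependent, and they lie in the same class by Mahler's theorem \cite[Theorem 3.2]{Bug}.

Conversely, suppose that $f$ preserves the class of every transcendental number. If $f$ were transcendental, Theorem \ref{introB} would give a $U$-number whose image is an $S$-number. So $F(x,f(x))=0$ for some irreducible $F\in\C[X,Y]$, which we normalize to have a coefficient equal to $1$. By hypothesis, every preimage of a rational point of the interval $f(U)$ is algebraic. Thus $F$ has infinitely many zeros in $\overline{\Q}^2$. By B\'ezout's theorem, every automorphism of $\C$ over $\overline\Q$ fixes $F$. Hence $F\in\overline\Q[X,Y]$, and $f$ is algebraic over $\Q(x)$.
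\end{proof}

\begin{rem}
We close with some comments on the hypotheses and the scope of the results.
\begin{enumerate}
\item The degree condition in Definition \ref{adm} cannot be relaxed in general. For $m\ge2$, Theorem \ref{main} gives Liouville numbers $\xi>0$ with $w_n(\xi^{1/m})=n$ for all $n<m$. The polynomials $qX^m-p$ show that $w_m(\xi^{1/m})=\infty$ for every Liouville number $\xi>0$.
\item Analyticity cannot be replaced by smoothness. There are transcendental $C^\infty$ functions which map every Liouville number to a Liouville number \cite{MarS}.
\item Theorem \ref{introA} does not describe which sequences have the form $(w_n(\alpha))_{n\ge1}$. It says that any two such sequences occur together for $\xi$ and $f(\xi)$.
\end{enumerate}
\end{rem}

\begin{thebibliography}{99}

\bibitem{AS} K. Alnia\c{c}{\i}k and \'E. Saias, \emph{Une remarque sur les $G_\delta$-denses}, Arch. Math. (Basel) 62 (1994), 425--426.

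\bibitem{AA} A. C. Antoulas and B. D. O. Anderson, \emph{On the scalar rational interpolation problem}, IMA J. Math. Control Inform. 3 (1986), 61--88.

\bibitem{BS} A. Baker and W. M. Schmidt, \emph{Diophantine approximation and Hausdorff dimension}, Proc. London Math. Soc. (3) 21 (1970), 1--11.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989), 337--357.

\bibitem{Bug} Y. Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge Tracts in Mathematics 160, Cambridge University Press, 2004.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) 147 (1998), 93--141.

\bibitem{FalBook} K. J. Falconer, \emph{Fractal geometry: mathematical foundations and applications}, 2nd ed., Wiley, 2003.

\bibitem{Fal} K. J. Falconer, \emph{Sets with large intersection properties}, J. London Math. Soc. (2) 49 (1994), 267--280.

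\bibitem{Gra} D. R. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984), 600--634.

\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. (2) 148 (1998), 339--360.

\bibitem{Low} K. L\"owner, \emph{\"Uber monotone Matrixfunktionen}, Math. Z. 38 (1934), 177--216.

\bibitem{Mah32} K. Mahler, \emph{Zur Approximation der Exponentialfunktion und des Logarithmus. I, II}, J. Reine Angew. Math. 166 (1932), 118--150.

\bibitem{Mah84} K. Mahler, \emph{Some suggestions for further research}, Bull. Austral. Math. Soc. 29 (1984), 101--108.

\bibitem{Mai} E. Maillet, \emph{Introduction \`a la th\'eorie des nombres transcendants et des propri\'et\'es arithm\'etiques des fonctions}, Gauthier-Villars, 1906.

\bibitem{MarI} D. Marques, \emph{Mahler's problem on Liouville numbers I. Analytic rigidity} (also circulated as \emph{A negative answer to Mahler's question on Liouville numbers}), arXiv:2609.14202.

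\bibitem{MarII} D. Marques, \emph{Mahler's problem on Liouville numbers II. Rational maps}, arXiv:2611.07177.

\bibitem{MarS} D. Marques, \emph{Smooth diffeomorphisms and Mahler's problem on Liouville numbers}, arXiv:2609.00376.

\bibitem{MM15} D. Marques and C. G. Moreira, \emph{On a variant of a question proposed by K. Mahler concerning Liouville numbers}, Bull. Aust. Math. Soc. 91 (2015), 29--33.

\bibitem{MM17} D. Marques and C. G. Moreira, \emph{A positive answer for a question proposed by K. Mahler}, Math. Ann. 368 (2017), 1059--1062.

\bibitem{MS} D. Marques and J. Schleischitz, \emph{On a problem posed by Mahler}, J. Aust. Math. Soc. 100 (2016), 86--107.

\bibitem{Sch} W. M. Schmidt, \emph{$T$-numbers do exist}, Symposia Mathematica IV, Academic Press, 1970, 3--26.

\bibitem{Spr} V. G. Sprind\v{z}uk, \emph{Mahler's problem in metric number theory}, Translations of Mathematical Monographs 25, American Mathematical Society, 1969.

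\end{thebibliography}

\end{document}
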